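\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\bs}{\par\bigskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\sk}{\par\smallskip}
\newcommand{\bsn}{\par\bigskip\noindent}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\skn}{\par\smallskip\noindent}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\ddc}{dd^c}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\rmax}{\widetilde{\max}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\begin{document}
\title[Partially positive nef line bundles]{Converse of the Andreotti--Grauert theorem\\for nef line bundles}
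\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a nef line bundle on a smooth complex projective variety of dimension $n$ is $q$-ample if and only if it has a smooth metric whose curvature has at least $n-q$ positive eigenvalues at every point. This is deduced from a numerical criterion for the partial positivity of nef classes on compact K\"ahler manifolds. We also extend the analyticity of the null locus to nef classes which are not big.
\end{abstract}
\maketitle

\centerline{\bf Introduction}
\bsn
Let $L$ be a line bundle on a connected compact complex manifold $X$ of dimension $n$, and let $0\les q<n$. One calls $L$ {\it $q$-positive} if it has a smooth Hermitian metric whose curvature has at least $n-q$ positive eigenvalues everywhere. One calls it {\it $q$-ample} if, for every coherent sheaf $\mathcal F$, we have $H^j(X,\mathcal F\otimes L^m)=0$ for $j>q$ and $m\gg0$. The first property implies the second by Andreotti and Grauert \cite{AG}. Demailly, Peternell and Schneider \cite{DPS2} asked whether the converse holds on projective manifolds, see also \cite{To}. It does if $q=0$, if $L$ is semiample (Matsumura \cite{Ma}), and if $q=n-1$ (Yang \cite{Ya}). It fails in general, by examples of Ottem \cite{Ot} with $n/2-1<q<n-2$. We settle the question for all {\it nef} line bundles.
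\msn
{\bf Theorem 1.} {\it Let $L$ be a nef line bundle on a smooth complex projective variety $X$, and let $H$ be an ample divisor. The following conditions are equivalent.
\skn
{\rm(a)} $L$ is $q$-positive.
\skn
{\rm(b)} $L$ is $q$-ample.
\skn
{\rm(c)} $L^{p-q}\cdot H^q\cdot V>0$ for every irreducible subvariety $V\subset X$ of dimension $p>q$.}
\ms
For semiample $L$, condition (c) says that the associated morphism has fibers of dimension at most $q$, and the metric is pulled back from the target. A nef line bundle need not define any morphism, and the curvature in (a) cannot always be taken semipositive, see Example~3.3a. So we must allow negative eigenvalues, and keep them much smaller than the positive ones. This can be done for arbitrary nef classes on K\"ahler manifolds.
\sk
Let $(X,\om)$ be a connected compact K\"ahler manifold of dimension $n$, and let $\al\in H^{1,1}(X,\R)$ be nef. A {\it subvariety} means an irreducible closed analytic subset. We say that a subvariety $V$ of dimension $p$ is {\it $q$-null} if
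$$p>q\quad\hbox{and}\quad\int_V\al^{p-q}\om^q=0.
\leqno(1)$$
We denote the eigenvalues of a real $(1,1)$-form $\theta$ with respect to $\om$ by $\la_1(\theta)\les\dots\les\la_n(\theta)$.
\msn
{\bf Theorem 2.} {\it The following conditions are equivalent.
\skn
{\rm(i)} There is no $q$-null subvariety in $X$.
\skn
{\rm(ii)} For every $K>0$ there are $\ep>0$ and a smooth form $\theta\in\al$ such that
$$\la_1(\theta)>-\ep,\qquad\la_{q+1}(\theta)>K\ep\qquad\hbox{on }X.
\leqno(2)$$
{\rm(iii)} There is a smooth form $\theta\in\al$ with $\la_1(\theta)+\dots+\la_{q+1}(\theta)>0$ on $X$.}
\ms
For $q=0$ this is the theorem of Demailly and P\u aun \cite{DP} that a nef class with positive volume on every subvariety is K\"ahler. The proof also controls the null subvarieties when they exist.
\msn
{\bf Theorem 3.} {\it There are finitely many $q$-null subvarieties such that every $q$-null subvariety is contained in one of them. In particular the union of all $q$-null subvarieties is a closed analytic subset, and it is different from $X$ if $\int_X\al^{n-q}\om^q>0$.}
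\ms
The case $q=0$ is due to Collins and Tosatti \cite{CT}, extending Nakamaye \cite{Na}, and is vacuous unless $\al$ is big. For the class of a semiample line bundle, Theorem~3 is the upper semicontinuity of fiber dimension. From Theorem~2 we get the following, which is due to Sommese \cite{So} in the semiample case.
\msn
{\bf Theorem 4.} {\it Let $L$ be a nef line bundle on a compact K\"ahler manifold $X$ such that $c_1(L)$ has no $q$-null subvariety. Then
$$H^j(X,\Omega_X^i\otimes L)=0\qquad(i+j>n+q).
\leqno(3)$$
If $D$ is the zero set of a nonzero section of a positive power of $L$, then $X\setminus D$ has the homotopy type of a CW complex of dimension at most $n+q$. Hence $H^k(X,\Z)\to H^k(D,\Z)$ is bijective for $k<n-q-1$ and injective for $k=n-q-1$.}
\ms
The main new step is Proposition~1.2. It gives a positive current in the class $\al+t\om$ having $n-q$ eigenvalues at least of the order of $t^{q/(q+1)}$, which is much larger than $t$. Its proof combines a duality argument in the spirit of Lamari \cite{La} with an auxiliary Monge--Amp\`ere equation, a device introduced by Chiose \cite{Ci} and developed by Popovici \cite{Po}. The induction over subvarieties follows \cite{DP}. The smoothing adapts arguments of B\l ocki and Ko\l odziej \cite{BK} and of G.~Chen \cite{Ch}. Numerical criteria of a related kind for Hessian type equations were proposed in \cite{Sz} and established in various cases, see for instance \cite{Ch}, \cite{DPi}; we do not use them.
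\sk
Section 1 contains the construction of the current. In Section 2 we smooth it and prove Theorems~2 and~3. Section 3 deals with line bundles, and ends with some examples.

\bs\bs
\vbox{\centerline{\bf 1. Currents with $n-q$ large eigenvalues}
\bsn
Here we collect some elementary lemmas, and then construct partially positive currents in small K\"ahler perturbations of a nef class.}
\msn
{\bf 1.1.~Admissible potentials.} Let $\eta$ be a Hermitian form on a $p$-dimensional vector space $T$ with a Hermitian metric. We identify Hermitian forms with real $(1,1)$-forms. Put
$$S(\eta):=\min_\Pi\,\tr_\Pi\eta=\la_1(\eta)+\dots+\la_{q+1}(\eta),
\leqno(1.1.1)$$
where $\Pi$ runs over the subspaces of dimension $q+1$ and $\tr_\Pi\eta$ is the trace of $\eta|_\Pi$. We set $S(\eta):=+\infty$ if $p\les q$. The function $S$ is concave and increasing. So for each $\de>0$ the set
$$\{\eta\mid\eta>0,\ S(\eta)>\de\}
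\leqno(1.1.2)$$
is open, convex, and stable under addition of semipositive forms. Neither $S$ nor any $\la_j$ decreases under restriction to a subspace. If $\eta\ges0$, the traces $\tr_\Pi\eta$ do not decrease when the metric is replaced by a smaller one.
\sk
Fix a smooth form $\theta\in\al$, and let $K,t>0$. We say that a smooth function $\ph$ is {\it $(K,t)$-admissible} at $x\in X$ if the form
$$\eta=\theta+t\om+\ddc\ph$$
belongs at $x$ to the set (1.1.2) with $\de=Kt$. If $x$ is a smooth point of a subvariety $V$, and this holds for the restriction of $\eta$ to $T_xV$, we say that $\ph$ is $(K,t)$-admissible {\it along $V$} at $x$. For this $\ph$ need only be defined on $V$ near $x$. Admissibility implies admissibility along $V$.
\sk
We use the regularized maximum $\rmax$ with a parameter $e>0$, see \cite[Ch.~I, 5.18--5.19]{De1}. It is a smooth function lying between $\max$ and $\max+e$. Call an argument $f_j$ {\it active} at a point if $f_j\ges\max_kf_k-2e$ there. The other arguments can be omitted near that point, and
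$$\ddc\,\rmax(f_1,\dots,f_r)\ges\sum_ja_j\,\ddc f_j,\qquad a_j\ges0,\quad\sum_ja_j=1,
\leqno(1.1.3)$$
where the sums run over the active arguments. Hence the regularized maximum is $(K,t)$-admissible at any point where all the active arguments are. We take $e=1/4$ unless otherwise stated.
\msn
{\bf Lemma 1.1a.} {\it Let $0<t\les t_0$ and $\tau:=t/(2t_0)$. Let $\ph_0,\ell$ be smooth functions near $x$ with
$$\theta+\tfrac t4\om+\ddc\ph_0>0,\qquad\ddc\ell\ges-\tfrac t4\om.$$
If $\ph$ is $(2K,t_0)$-admissible at $x$, then $\tau\ph+(1-\tau)\ph_0+\ell$ is $(K,t)$-admissible at $x$. The same holds along $V$.}
\msn
{\it Proof.} Since $\tau t_0=t/2$, the hypotheses give
$$\theta+t\om+\ddc\bigl(\tau\ph+(1-\tau)\ph_0+\ell\bigr)\ges\tau(\theta+t_0\om+\ddc\ph).$$
The right-hand side is positive, and its value of $S$ exceeds $2\tau Kt_0=Kt$. \qed
\ms
As $\al$ is nef, a function $\ph_0$ as in the lemma exists on all of $X$ for every $t>0$.
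\msn
{\bf Lemma 1.1b.} {\it Let $\eta,N$ be Hermitian forms on $T$, where $N\ges0$ has kernel $T'$. If $\eta|_{T'}>0$ and $S(\eta|_{T'})>\de$, then $\eta+CN>0$ and $S(\eta+CN)>\de$ for $C\gg0$. For continuous families over a compact set, $C$ can be chosen uniformly.}
\msn
{\it Proof.} Suppose $\tr_{\Pi_k}(\eta+C_kN)\les\de$ with $C_k\to\infty$ and $\dim\Pi_k=q+1$. A limit $\Pi$ of the $\Pi_k$ satisfies $\tr_\Pi N=0$ and $\tr_\Pi\eta\les\de$. Then $\Pi\subset T'$, a contradiction. The same argument with lines gives positivity. It also applies when the point of the compact set varies with $k$. \qed
\msn
{\bf Lemma 1.1c.} {\it Let $\mu_1\les\dots\les\mu_p$ be real numbers with $q<p\les n$, and put $m:=p-q$. Assume $\mu_1\ges-b$ and $\mu_{q+1}\ges2^{n+1}b$ for some $b\ges0$. Then the elementary symmetric function $\sigma_m$ satisfies $\sigma_m(\mu)\ges\frac12\mu_{q+1}^m$.}
\msn
{\it Proof.} Put $P:=\mu_{q+2}\cdots\mu_p$. We have $|\mu_i|\les\mu_{q+1}$ for $i\les q$. So every negative term of $\sigma_m(\mu)$ has absolute value at most $bP$. There are at most $2^n$ terms, and one of them is $\mu_{q+1}P$. Hence $\sigma_m(\mu)\ges(\mu_{q+1}-2^nb)P\ges\frac12\mu_{q+1}^m$. \qed
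\msn
{\bf 1.2.~Construction of the current.} In this subsection and in 2.1, $(Y,\ka)$ is a connected compact K\"ahler manifold of dimension $p>q$, and $\be$ is a nef class on $Y$ with
$$\int_Y\be^{p-q}\ka^q>0.
\leqno(1.2.1)$$
Eigenvalues and traces are taken with respect to $\ka$. The coefficients of a $(1,1)$-current $T$ are regarded as generalized functions. Then $\tr_\Pi T$ is a generalized function for any smooth field $\Pi$ of complex $(q+1)$-planes on an open subset of $Y$.
\msn
{\bf Proposition 1.2.} {\it There is $c_0>0$ such that, for every $t\in(0,1]$, the class $\be+t\ka$ contains a closed positive current $T$ with
$$\tr_\Pi T\ges\de(t):=c_0\,t^{q/(q+1)}
\leqno(1.2.2)$$
for every local smooth field $\Pi$ of $(q+1)$-planes.}
\msn
{\it Proof.} Let $d\mu$ be the probability measure proportional to $\ka^p$. Let $G\to Y$ be the Grassmann bundle of $(q+1)$-planes in the tangent bundle. Let $dm$ be the measure on $G$ defined by $d\mu$ and the invariant probability measures on the fibers.
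\sk
Denote by $\mathcal K$ the set of closed positive currents in $\be+t\ka$. It is convex and weakly compact. Denote by $\mathcal P$ the convex set of smooth positive functions $f$ on $G$ with $\int f\,dm=1$. Put
$$B(T,f):=\int_Gf\,\tr_\Pi T\,dm\qquad(T\in\mathcal K,\ f\in\mathcal P).$$
This is the value of $T$ on a smooth test form depending linearly on $f$. So $B$ is affine in each variable and continuous in $T$. Since $\mathcal K$ is compact, the minimax theorem \cite[Thm.~2]{Fa} gives
$$\max_{T\in\mathcal K}\,\inf_{f\in\mathcal P}B(T,f)=\inf_{f\in\mathcal P}\,\max_{T\in\mathcal K}B(T,f).
\leqno(1.2.3)$$
\sk
We bound the right-hand side from below. Given $f$, let $F$ be its integral along the fibers. Then $F>0$ and $\int F\,d\mu=1$. By Yau's theorem \cite{Yau} there is a K\"ahler form $\eta\in\be+t\ka$ with
$$\eta^p=vF\,\ka^p,\qquad v:=\int_Y(\be+t\ka)^p\Big/\int_Y\ka^p.$$
All the mixed intersection numbers of $\be$ and $\ka$ are nonnegative. So (1.2.1) gives $v\ges c_1t^q$, with $c_1>0$ independent of $t$. Put $P:=\la_{q+2}(\eta)\cdots\la_p(\eta)$. Then
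$$\int_YP\,d\mu\les\binom p{q+1}\int_Y(\be+\ka)^{p-q-1}\ka^{q+1}\Big/\int_Y\ka^p=:c_2,
\leqno(1.2.4)$$
because $P$ is one of the terms of $\sigma_{p-q-1}(\la(\eta))$. With $k:=q+1$ we have
$$S(\eta)\ges\la_k(\eta)\ges\bigl(\la_1(\eta)\cdots\la_k(\eta)\bigr)^{1/k}=(vF/P)^{1/k}.$$
On the other hand, H\"older's inequality gives
$$1=\int_YF\,d\mu\les\Bigl(\int_YF\,(F/P)^{1/k}d\mu\Bigr)^{k/(k+1)}\Bigl(\int_YP\,d\mu\Bigr)^{1/(k+1)}.$$
Combining these with (1.2.4), we obtain
$$B(\eta,f)\ges\int_YS(\eta)F\,d\mu\ges(v/c_2)^{1/k}\ges c_0\,t^{q/(q+1)},\qquad c_0:=(c_1/c_2)^{1/k}.$$
\sk
By (1.2.3) there is $T\in\mathcal K$ with $B(T,f)\ges\de(t)\int f\,dm$ for every smooth $f\ges0$. Let $\Pi$ be a local plane field, and let $g\ges0$ be a test function in its domain. Choose such functions $f$ with fiber integral $g$, concentrating on the graph of $\Pi$. The corresponding test forms converge uniformly, and $T$ has order zero. We get (1.2.2) in the limit. \qed

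\bs\bs
\vbox{\centerline{\bf 2. Smoothing and induction over subvarieties}
\bsn
We smooth the current away from an analytic subset, transfer the result to singular subvarieties, and deduce Theorems~2 and~3.}
\msn
{\bf 2.1.~Smoothing on a manifold.} Keep the notation of 1.2. Fix a smooth form $\theta_Y\in\be$, and define admissibility on $Y$ by means of $\theta_Y$ and $\ka$.
\msn
{\bf Proposition 2.1.} {\it For every $K>0$ there are $t_0>0$ and a closed analytic subset $Z\subsetneq Y$ with the following property. For every open set $U\supset Z$ and every $A>0$, there is $\psi\in C^\infty(Y)$ such that $\psi>A$ on $Y\setminus U$, and $\psi$ is $(K,t_0)$-admissible wherever $\psi\ges0$.}
\msn
{\it Proof.} We first fix some data which do not depend on $t$. Take finitely many coordinate balls $B_i(4)=\{|z|<4\}$ such that the balls $B_i(1)$ cover $Y$. We may assume that each $B_i(4)$ carries a metric $\ka_i$ with constant coefficients satisfying $\ka/2\les\ka_i\les2\ka$. Take smooth functions $g_i$ on $B_i(4)$ and a constant $C_1>0$ with
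$$g_i=0\ \hbox{ on }B_i(1),\qquad g_i=-1\ \hbox{ on }\partial B_i(2),\qquad\ddc g_i\ges-C_1\ka\ \hbox{ on }B_i(3).$$
Write $B_i(x,r)$ for the closed ball of center $x$ and radius $r$ in the $i$-th chart. Choose $\Lambda\ges2$ such that $B_j(x,s)\subset B_i(x,\Lambda s)$ for all $i,j$, all $x\in\overline{B_i(2)}\cap\overline{B_j(2)}$, and all small $s$. Fix a smooth convolution kernel $\rho\ges0$ of integral $1$, supported in the unit ball.
\sk
Since $\de(t)/t\to\infty$ as $t\to0$, we can choose $t\in(0,1]$ with $\de(t)/4>2Kt$. Put $t_0:=2t$. Write the current of Proposition~1.2 as $T=\theta_Y+t\ka+\ddc\ph$, with $\ph$ quasi-plurisubharmonic and $\ph\les0$. Choose smooth $h_i$ on $B_i(4)$ with $\ddc h_i=\theta_Y+t\ka$ and $h_i\les0$ on $\overline{B_i(3)}$. For small $s>0$ put
$$u_i:=h_i+\ph,\qquad u_{i,s}:=u_i*\rho_s,\qquad\ph_{i,s}:=u_{i,s}-h_i.$$
Let $\Pi$ be a plane field which is constant in the $i$-th chart. As $T\ges0$, its trace on $\Pi$ with respect to $\ka_i$ is at least $\de(t)/2$. This inequality has constant coefficients, so it is preserved by convolution. Returning to $\ka$, we get
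$$\ddc u_{i,s}\ges0,\qquad S(\ddc u_{i,s})\ges\de(t)/4\qquad\hbox{on }B_i(2).
\leqno(2.1.1)$$
\sk
We next compare the functions $\ph_{i,s}$. For $x\in\overline{B_i(2)}$ and $0<r\les1$, set
$$M_i(x,r):=\max_{B_i(x,r)}u_i\les0.$$
This is increasing and convex in $\log r$, and continuous in $x$ for $r<1$. The function $w:=M_i(x,\Lambda s)-u_i$ is superharmonic and nonnegative on $B_i(x,2s)$. Take a point $y\in B_i(x,s/2)$ with $u_i(y)=M_i(x,s/2)$. The mean value inequality on $B_i(y,3s/2)\supset B_i(x,s)$ gives $(w*\rho_s)(x)\les C\,w(y)$, where $C$ depends only on $p$ and $\rho$. By convexity,
$$w(y)=M_i(x,\Lambda s)-M_i(x,s/2)\les\log(2\Lambda)\,\frac{|M_i(x,\Lambda s)|}{|\log\Lambda s|}.$$
So there is a constant $C_0>0$, independent of $t$, such that
$$0\les M_i(x,\Lambda s)-u_{i,s}(x)\les C_0\,\frac{|M_i(x,\Lambda s)|}{|\log\Lambda s|}.
\leqno(2.1.2)$$
Define
$$\tau:=\frac t{2C_1},\qquad c:=\frac\tau{10\,C_0}.$$
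In what follows $t$ is fixed, and the error terms are uniform in $x$ as $s\to0$. For $x\in\overline{B_i(2)}\cap\overline{B_j(2)}$ we have
$$\ph_{j,s}(x)\les\max_{B_j(x,s)}\ph+O(s)\les M_i(x,\Lambda s)-h_i(x)+O(s).$$
If $\ph_{j,s}(x)\ges4c\log s$, this gives $|M_i(x,\Lambda s)|\les4c\,|\log s|+O(1)$. Using (2.1.2), we conclude that for small $s$
$$\ph_{j,s}(x)\ges4c\log s\quad\Longrightarrow\quad\ph_{j,s}(x)-\ph_{i,s}(x)\les5C_0c=\tau/2.
\leqno(2.1.3)$$
\sk
As $r\downarrow0$, the quotient $M_i(x,r)/\log r$ decreases to the Lelong number $\nu(x)$ of $T$, suitably normalized. The set $Z:=\{\nu\ges c\}$ is a proper closed analytic subset by Siu's theorem \cite{Si}. Let $U\supset Z$ be open. By monotonicity and compactness, for small $r$ we have $M_i(x,r)>c\log r$ on all of $\overline{B_i(1)}\setminus U$. Together with (2.1.2), this gives for small $s$
$$\ph_{i,s}\ges c\log s-O(1)\ges2c\log s\qquad\hbox{on }\overline{B_i(1)}\setminus U.
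\leqno(2.1.4)$$
\sk
Let $\Psi(x)$ be the regularized maximum, with parameter $e=\min(\tau/8,1/4)$, of the constant $3c\log s$ and the numbers $\ph_{i,s}(x)+\tau g_i(x)$ for those $i$ with $x\in B_i(2)$. To see that $\Psi$ is smooth, take $x\in\partial B_j(2)$. If $\ph_{j,s}(x)<4c\log s$, the $j$-th argument is less than $3c\log s-1$ for small $s$. Otherwise, choose $i$ with $x\in B_i(1)$. By (2.1.3) the $j$-th argument is then smaller than the $i$-th by at least $\tau/2$. In both cases the $j$-th argument is inactive near $x$. So $\Psi\in C^\infty(Y)$.
\sk
Put $\psi:=\Psi-3c\log s-1$. By (2.1.4) we have $\psi\ges c\,|\log s|-1>A$ on $Y\setminus U$ for small $s$. Where $\psi\ges0$, the constant argument is inactive. The other arguments satisfy
$$\theta_Y+2t\ka+\ddc(\ph_{i,s}+\tau g_i)\ges\ddc u_{i,s}+\tfrac t2\ka.$$
They are therefore $(K,t_0)$-admissible by (2.1.1) and the choice of $t$. The assertion now follows from (1.1.3). \qed
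\msn
{\bf 2.2.~Singular subvarieties.} We return to $(X,\om)$ and $\theta\in\al$. For a closed analytic subset $Z'\subsetneq X$ and any $\ep>0$, there is a function $\ell\les0$ which is smooth on $X\setminus Z'$, tends to $-\infty$ along $Z'$, and satisfies $\ddc\ell\ges-\ep\om$. One takes a small multiple of the function in \cite[Lem.~2.1]{DP}.
\msn
{\bf Proposition 2.2.} {\it Let $V\subset X$ be a subvariety which is not $q$-null, and let $K>0$. There are $t_V>0$ and a closed analytic subset $W\subsetneq V$ containing $\Sing V$ with the following property. Let $0<t\les t_V$ and $A>0$. Let $Z'\subset X$ be a closed analytic subset containing $W$ but not $V$, and let $U\supset Z'$ be open in $X$. Then there is $\psi\in C^\infty(V\setminus Z')$ such that
\skn
{\rm(A)} $\psi$ tends to $-\infty$ along $Z'\cap V$, and $\psi>A$ on $V\setminus U$,
\skn
{\rm(B)} $\psi$ is $(K,t)$-admissible along $V$ wherever $\psi\ges0$.}
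\msn
{\it Proof.} Put $p:=\dim V$. For given $t$ and $Z'$, choose $\ph_0\les0$ and $\ell\les0$ as in Lemma~1.1a, with $\ell$ tending to $-\infty$ along $Z'$. If $p\les q$, the condition on $S$ is vacuous. We then take $W=\Sing V$, $t_V=1$, and $\psi=\ph_0+\ell+C$ with $C\gg0$.
\sk
Assume $p>q$. Let $\pi:Y\to V$ be a resolution obtained by a sequence of blow-ups with smooth centers lying over $\Sing V$. There is an effective divisor $E$ supported in $\pi^{-1}(\Sing V)$ such that $-E$ is relatively ample. Hence there are $C\ges1$ and a K\"ahler form $\ka\ges\pi^*\om$ on $Y$ with
$$\ka=C\pi^*\om+\ddc\chi\qquad\hbox{on }Y\setminus E.
\leqno(2.2.1)$$
Here $\chi\les0$ is the logarithm of the squared norm of the canonical section of $\OO_Y(E)$ for a suitable metric. The class $\be:=\pi^*\al$ is nef, and it satisfies (1.2.1) because $\ka\ges\pi^*\om$. Apply Proposition~2.1 with $\theta_Y=\pi^*\theta$ and with $2CK$ in place of $K$. We get $t_0$ and $Z$, and we put
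$$t_V:=Ct_0,\qquad W:=\Sing V\cup\pi(Z).$$
\sk
Let $\psi_Y$ be the function given by that proposition for the open set $\pi^{-1}(U)$ and a constant $A'$. Consider $\psi_1:=\psi_Y+t_0\chi$ on $V\setminus\Sing V$. It is bounded above, and by (2.2.1)
$$\theta+t_V\om+\ddc\psi_1=\theta_Y+t_0\ka+\ddc\psi_Y.$$
Where $\psi_1\ges0$ we have $\psi_Y\ges0$. As $\om\les\ka$ on the smooth part of $V$, the function $\psi_1$ is $(2K,t_V)$-admissible along $V$ at such points. Now put
$$\psi:=\tau\psi_1+(1-\tau)\ph_0+\ell,\qquad\tau:=t/(2t_V).$$
Since $\psi\ges0$ implies $\psi_1\ges0$, Lemma~1.1a gives (B). The functions $\chi,\ph_0,\ell$ are bounded on the compact set $V\setminus U$ and do not depend on $A'$. So (A) holds for $A'\gg0$. \qed
\msn
{\bf 2.3.~Proof of Theorem~2.} It is clear that (ii) implies (iii).
\sk
Assume (iii), and suppose that $V$ is $q$-null of dimension $p$. Let $d$ be the largest integer less than $p-q$ with $\int_V\al^d\om^{p-d}>0$. Then $\int_V\al^{d+1}\om^{p-d-1}=0$. For some $c>0$, the form $\theta\wedge\om^q-c\,\om^{q+1}$ is nonnegative on every $(q+1)$-plane. Its product with a strongly positive form is therefore nonnegative on $V$. We multiply it by $\om_s^d\wedge\om^{p-q-1-d}$, where $\om_s\in\al+s\om$ is K\"ahler, and integrate. Letting $s\to0$, we get
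$$0=\int_V\al^{d+1}\om^{p-d-1}\ges c\int_V\al^d\om^{p-d}>0,$$
a contradiction. So (iii) implies (i).
\sk
Assume (i). We prove the following by induction on $\dim Z$.
\msn
{\bf Claim 2.3.} {\it For every closed analytic subset $Z\subset X$ and every $K>0$, there are $t>0$ and $\ph\in C^\infty(X)$ which is $(K,t)$-admissible at every point of $Z$.}
\ms
Condition (ii) follows from the case $Z=X$. Indeed, $\theta':=\theta+\ddc\ph$ then satisfies
$$\la_1(\theta')>-t,\qquad\la_{q+1}(\theta')>\Bigl(\frac K{q+1}-1\Bigr)t,
\leqno(2.3.1)$$
and $K$ is arbitrary.
\msn
{\it Proof of Claim~2.3.} There is nothing to prove if $Z$ is empty. Otherwise let $V_1,\dots,V_r$ be the irreducible components of $Z$ of maximal dimension. Apply Proposition~2.2 to each of them, obtaining $t_{V_j}$ and $W_j$. Let $Z'$ be the union of the $W_j$, the intersections $V_i\cap V_j$ for $i\ne j$, and the other components of $Z$. Then $\dim Z'<\dim Z$, and $Z\setminus Z'$ is a closed submanifold of $X\setminus Z'$.
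\sk
By the inductive hypothesis, some smooth function on $X$ is $(2K,t')$-admissible on $Z'$ for some $t'>0$. It is then so on an open set $U_1\supset Z'$. Let $t$ be the minimum of $t'$ and the $t_{V_j}$. Lemma~1.1a with $\ell=0$ gives $\ph'\in C^\infty(X)$ which is $(K,t)$-admissible on $U_1$. Adding a constant, we may assume $\ph'\ges1$.
\sk
Let $\psi_j$ be the function on $V_j\setminus Z'$ given by Proposition~2.2 for $t$, $Z'$, $U=U_1$ and $A=\max\ph'+1$. Define $f$ on $Z\setminus Z'$ by
$$f:=\rmax(\psi_j,\ph')\qquad\hbox{on }V_j\setminus Z'.$$
Where $\psi_j$ is active we have $\psi_j>0$, and $\ph'$ can be active only in $U_1$. So $f$ is $(K,t)$-admissible along $Z$ at every point of $Z\setminus Z'$. Moreover $f=\ph'$ near $Z'$ by (A). We can therefore extend $f-\ph'$ to a smooth function $g$ on $X$ with compact support in $X\setminus Z'$.
\sk
It remains to correct the normal directions. Take generators $f_{ab}$ of the ideal of $Z$ on the members of a finite open cover of $X$, and a partition of unity $\{\zeta_a\}$ subordinate to it. Put
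$$F:=\sum_{a,b}\zeta_a\,|f_{ab}|^2.$$
At each point $x\in Z$ the form $\ddc F$ is semipositive, and its kernel is $T_xZ$ if $x\notin Z'$. The set
$$Q:=Z\cap\bigl({\rm supp}\,g\cup(X\setminus U_1)\bigr)$$
is compact and disjoint from $Z'$. By Lemma~1.1b, the function $\ph:=\ph'+g+CF$ is $(K,t)$-admissible on $Q$ for $C\gg0$. At the points of $Z\setminus Q$, the function $\ph'+g$ coincides locally with $\ph'$ and is already admissible. Hence so is $\ph$. This proves Claim~2.3 and Theorem~2. \qed
\msn
{\bf 2.4.~Proof of Theorem~3.} It suffices to prove the following assertion: if a subvariety $V$ is not $q$-null, then all the $q$-null subvarieties of $V$ lie in one closed analytic subset $W\subsetneq V$. The theorem then follows by induction on the dimension, starting from $X$ and passing to the irreducible components of $W$.
\sk
Apply Proposition~2.2 with $K:=(q+1)(2^{n+1}+1)$, and put $t:=t_V$ and $Z':=W$. Let $V'\subset V$ be a subvariety of dimension $p>q$ which is not contained in $W$. We show that it is not $q$-null. Fix an open set $U\supset W$ with $V'\not\subset\overline U$.
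\sk
For $s>0$, choose $\ph_s\in C^\infty(X)$ with $\ph_s\ges1$ and $\theta+s\om+\ddc\ph_s>0$. Let $\psi$ be given by Proposition~2.2 with $A=\max\ph_s+1$. The function $\rmax(\psi,\ph_s)$ on $V\setminus W$ equals $\ph_s$ near $W$. So it extends to a smooth function $f$ on $X$. Put
$$\xi:=\theta+s\om+\ddc f\in\al+s\om.$$
Let $x\notin W$ be a smooth point of $V'$. If $\psi$ is inactive at $x$, then $\xi$ is positive on $T_xV'$. If $\psi$ is active, then $\psi(x)>0$, and (1.1.3) gives
$$\xi\ges a\,(\theta+\ddc\psi)\qquad\hbox{on }T_xV,$$
where $0\les a\les1$, and $a=1$ if $x\notin U$. As in (2.3.1), the eigenvalues of the restriction of $\xi$ to $T_xV'$ then satisfy
$$\mu_1\ges-at,\qquad\mu_{q+1}\ges2^{n+1}at.$$
By Lemma~1.1c, $\xi^{p-q}\wedge\om^q$ is nonnegative on $V'$. The lemma also shows that it is at least $c\,\om^p$ on $V'\setminus U$, with $c>0$ depending only on $n$, $p$, $q$ and $t$. Hence
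$$\int_{V'}(\al+s\om)^{p-q}\om^q\ges c\int_{V'\setminus U}\om^p>0.$$
The middle term does not depend on $s$. Letting $s\to0$, we see that $V'$ is not $q$-null. \qed

\bs\bs
\vbox{\centerline{\bf 3. Line bundles}
\bsn
We now prove Theorems~1 and~4, and discuss the scope of the hypotheses.}
\msn
{\bf 3.1.~Proof of Theorem~1.} The implication (a)\,$\Rightarrow$\,(b) is the theorem of \cite{AG}, see also \cite{DPS2}. For (c)\,$\Rightarrow$\,(a), apply Theorem~2 with $\al=c_1(L)$ and a K\"ahler form $\om\in c_1(H)$. By the $\partial\bar\partial$-lemma, the form $\theta$ in (2) is the curvature of a smooth metric on $L$.
\sk
For (b)\,$\Rightarrow$\,(c) we use two known results. The first is that $q$-ampleness is an open condition on the numerical class, see \cite[Thm.~8.3]{To}. The second is the algebraic form of the strong Morse inequalities, see \cite[\S12]{De2}, \cite{An}. It says that for nef divisors $F,G$ on a smooth projective variety $Y$ of dimension $p$, and for $0\les i\les p$,
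$$\sum_{j\les i}(-1)^{i-j}h^j\bigl(Y,k(F-G)\bigr)\les\frac{k^p}{p!}\sum_{j\les i}(-1)^{i-j}\binom pjF^{p-j}G^j+o(k^p).
\leqno(3.1.1)$$
\sk
Assume (b), and suppose that (c) fails for a subvariety $V$ of dimension $p$. Let $d$ be the largest integer less than $p-q$ with $L^d\cdot H^{p-d}\cdot V>0$. Then $L^{d+1}\cdot H^{p-d-1}\cdot V=0$. Let $\pi:Y\to V\subset X$ be a projective resolution. We apply (3.1.1) with
$$F=\pi^*H,\qquad G=a\,\pi^*L,\qquad i=d+1,$$
where $a$ is a positive integer. The sum on the right is a polynomial in $a$ with leading term
$$-\binom pd\,(L^d\cdot H^{p-d}\cdot V)\,a^d.$$
Fix $a$ so large that this sum is negative and $M:=aL-H$ is $q$-ample.
\sk
We have $F-G=-\pi^*M$. By Serre duality and the Grauert--Riemenschneider vanishing theorem,
$$h^j(Y,-k\pi^*M)=h^{p-j}\bigl(X,\pi_*K_Y\otimes\OO_X(kM)\bigr).$$
For $j\les d$ we have $p-j>q$, so this number is zero for $k\gg0$. The left-hand side of (3.1.1) then reduces to $h^{d+1}(Y,-k\pi^*M)\ges0$, while the right-hand side is negative for $k\gg0$. This contradiction proves Theorem~1. \qed
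\msn
{\bf 3.2.~Proof of Theorem~4.} Take a metric on $L$ whose curvature $\theta$ satisfies (2). For $R>1$, the form $\om':=\theta+R\ep\om$ is K\"ahler. The eigenvalues of $\theta$ with respect to $\om'$ are $\gamma_a=\la_a/(\la_a+R\ep)$, where $\la_a=\la_a(\theta)$. They satisfy
$$-\frac1{R-1}<\gamma_a<1\quad\hbox{for all }a,\qquad\gamma_a>1-\frac R{K+R}\quad\hbox{for }a>q.$$
In a frame diagonalizing $\theta$ and $\om'$, the curvature operator of the Bochner--Kodaira--Nakano identity multiplies $dz_I\wedge d\bar z_J$ by
$$\sum_{a\in I\cap J}\gamma_a-\sum_{a\notin I\cup J}\gamma_a,
\leqno(3.2.1)$$
see \cite[Ch.~VII]{De1}. If $|I|+|J|>n+q$, the first sum has at least $q+1$ more terms than the second. So (3.2.1) is at least
$$1-\frac{(n+1)R}{K+R}-\frac q{R-1},$$
which is positive for $K\gg R\gg1$. This proves (3). (The change of metric is the one used by Girbau \cite{Gi} for semipositive curvature.)
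\sk
Let $\sigma$ be the section defining $D$. Then $-\log|\sigma|^2$ is an exhaustion function on $X\setminus D$ whose Levi form has at least $n-q$ positive eigenvalues. We can approximate it by a Morse exhaustion function with the same property. At a critical point the real Hessian then has at least $n-q$ positive eigenvalues, so the index is at most $n+q$. This gives the assertion on the homotopy type. The last assertion follows, since
$$H^k(X,D;\Z)\cong H_{2n-k}(X\setminus D,\Z)=0\qquad(k<n-q).$$
Theorem~4 is proved. \qed
\msn
{\bf 3.3.~Scope of the results.} Nefness is used in the Monge--Amp\`ere equation of 1.2, in the change of scale of Lemma~1.1a, and in (3.1.1). It cannot be dropped from the equivalence of (a) and (b) in Theorem~1, by \cite{Ot}. The next example shows that negative eigenvalues cannot be avoided either.
\msn
{\bf Example 3.3a.} Let $\mathcal E$ be the nonsplit extension of the trivial line bundle by itself on an elliptic curve. Put $\Sigma:=\PP(\mathcal E)$ and $L_0:=\OO_\Sigma(1)$. Then $L_0$ is nef, $L_0^2=0$, and $L_0$ is not numerically trivial. So it satisfies (c) with $q=1$, and is $1$-positive. It has no smooth metric with semipositive curvature, see \cite[Ex.~1.7]{DPS1}.
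\sk
Let $q\ges1$, and let $X$ be the product of $q$ copies of $\Sigma$ and a polarized manifold. Let $L$ be the external product of the $q$ copies of $L_0$ and the polarization. Then $L$ is nef and $q$-positive. It is not $(q-1)$-ample, since $L^{n-q+1}$ is numerically zero. Restricting to a factor $\Sigma$, we see that $L$ has no smooth semipositive metric. Thus $L$ is not semiample, and one cannot replace the first inequality in (2) by $\la_1(\theta)\ges0$.
\msn
{\bf Example 3.3b.} In Theorem~3 it is essential to consider null subvarieties of all dimensions. Lesieutre and Ottem \cite{LO} construct a nef line bundle on a threefold which has degree zero on a countably infinite set of curves and on no other curve. The union of its $0$-null curves is therefore not a closed analytic subset.
\msn
{\bf Remark 3.3.} Condition (iii) of Theorem~2 refers to a K\"ahler metric. We do not know whether a nef class on a compact K\"ahler manifold satisfies (i) as soon as it contains a form with $n-q$ positive eigenvalues everywhere. The argument of 3.1 proves this for line bundles on projective manifolds.

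\end{document}
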